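# The Erdős–Volkmann problem in simple groups over local fields

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $K$ be a non-archimedean local field, that is, a finite extension of $\mathbb Q_p$ or of $\mathbb F_p((t))$. We write $\dim_H$ for Hausdorff dimension, normalized so that $\dim_HK=1$. The word Borel always means Borel measurable.

Erdős and Volkmann [EV] constructed Borel subgroups of $\mathbb R$ of every dimension between $0$ and $1$, and raised the same question for subrings. Edgar and Miller [EM], and independently Bourgain [B], showed that there are no such subrings. The paper [EM] also treats $\mathbb C$ and $\mathbb Q_p$. Lindenstrauss and de Saxcé [LS] proved that $SU(2)$ has no dense Borel subgroup of intermediate dimension, and de Saxcé [S] extended this to all connected simple real Lie groups.

Over $K$, much is known about closed subgroups ([BS], [P]), and there is a discretized sum-product theorem in characteristic zero [SG]. As far as we know, the question for Borel subgroups has remained open, even for $SL_2$. We answer it for all types and in all characteristics.

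**Main Theorem.** *Let $\mathbf G$ be a simply connected, absolutely almost simple algebraic group over $K$. Let $\Gamma$ be a Borel subgroup of $\mathbf G(K)$ whose closure is open. Then either $\dim_H\Gamma=0$ or $\Gamma$ is open. In particular, every proper dense Borel subgroup of $\mathbf G(K)$ has dimension zero.*

In contrast with the real case, simple connectedness cannot be dropped. Let $K=\mathbb F_p((t))$. The determinant is an open homomorphism from $PGL_p(K)$ onto the infinite compact group $K^*/(K^*)^p$. In the chart $x_{11}=1$ we may take the determinant as a coordinate near the identity. The kernel is then locally $K^{p^2-2}\times\mathbb F_p((t^p))$. So the preimage of a countable dense subgroup is a dense Borel subgroup of dimension $p^2-2+\frac1p$.

Closed subfields also produce intermediate dimensions. The next two theorems show that subfields and inseparable isogenies account for all such examples.

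**Theorem A.** *Let $E$ be a Borel subring of $K$ with $\dim_HE>0$. Then $E$ is an open subring of a closed subfield $L$ with $[K:L]<\infty$, and $\dim_HE=1/[K:L]$.*

**Theorem B.** *Let $\mathbf G$ be an absolutely simple adjoint group over $K$. Let $\Gamma\subset\mathbf G(K)$ be a Zariski dense Borel subgroup with $\dim_H\Gamma>0$. Then there are a closed subfield $L$ with $[K:L]<\infty$, an absolutely simple adjoint group $\mathbf H$ over $L$ with simply connected cover $\widetilde{\mathbf H}$, and an isogeny $\varphi:\mathbf H_K\to\mathbf G$ with nonzero derivative, such that*

*(i) $\varphi(\mathbf H(L))$ contains a neighborhood of the identity in $\Gamma$;*

*(ii) $\Gamma$ contains the image of an open subgroup of $\widetilde{\mathbf H}(L)$.*

*Suppose also that the characteristic is not $2$ or $3$ and does not divide the degree of the simply connected cover of $\mathbf G$. Then $\Gamma$ is closed and*
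$$\dim_H\Gamma=\frac{\dim\mathbf G}{[K:L]}.$$

The proof in [S] rests on a discretized product theorem. We use no such theorem, and deduce the result for groups from the result for rings. Theorem A is proved in §2 by adapting the argument of [EM]. The subfield arises from a set of ratios, as it does there and in the finite field estimate of Katz and Shen [KS]. In §3 we bound characters. The main new step is §4. There Theorem A shows that conjugation by any element near the identity agrees, to any prescribed order, with a word whose constants lie in $\Gamma$. In §5 we use these words to build an absolutely continuous measure on $\Gamma$. Theorem B follows in §6 from a theorem of Pink.

## §1 Preliminaries

We denote by $\mathcal O$ the ring of integers of $K$, by $t$ a uniformizer, and by $q$ the order of the residue field, so that $|t|=q^{-1}$. Vectors and matrices carry the maximum norm, and balls are closed.

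The notation $X\lesssim Y$ means $X\le CY$. Constants may depend on the field, groups and measures under discussion. They never depend on the scales $m,n,\delta$, on variable points, or on the unitary representation $\pi$. Unnumbered constants $C,c>0$ may change from line to line.

We write $A^{\times r}$ for a Cartesian power and $S^l$ for an $l$-fold product set. An *$n$-piece* of a compact set is a nonempty intersection of that set with a ball of radius $q^{-n}$. A set $A\subset K^a$ is *thick* if some $A^{\times r}$ contains a compact set of positive dimension. We will prove all three theorems with "thick" in place of "Borel of positive dimension".

We begin with four elementary lemmas.

**Lemma 1.1.** *A homomorphism between second countable locally compact groups is continuous if its graph is $\sigma$-compact.*

*Proof.* By Baire's theorem, some compact part of the graph projects onto a set with nonempty interior. The map is continuous on that set, and therefore everywhere. ∎

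**Lemma 1.2.** *Let $f,f_1,\dots,f_r$ be regular functions on an affine variety over $\overline K$. Suppose that $f$ vanishes at the common zeros of the $f_i$. Then $|f|^C\lesssim\max_i|f_i|$ on any fixed bounded set.*

*Proof.* By the Nullstellensatz, a power of $f$ lies in the ideal generated by the $f_i$. ∎

**Lemma 1.3.** *Let $Q\subset\mathcal O^a$ be compact. Let $\sigma$ be a finite, monotone, subadditive function on the compact subsets of $Q$, continuous along decreasing sequences, with $\sigma(\emptyset)=0<\sigma(Q)$. Then there is a nonempty compact $Q'\subset Q$ such that every $n$-piece $B$ of $Q'$, for $n\ge1$, satisfies*
$$\sigma(B)\gtrsim q^{-(a+1)n}.$$

*Proof.* Give each ball of radius $q^{-n}$ in $\mathcal O^a$, for $n\ge1$, the weight $\frac12\sigma(Q)q^{-(a+1)n}$. The weights add up to at most $\frac12\sigma(Q)$. List the balls so that each occurs infinitely often. Starting from $Q$, go through the list, and delete a ball whenever $\sigma$ of its intersection with the current set is less than its weight.

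Each ball changes the set at most once, so the limit set $Q'$ has $\sigma(Q')\ge\frac12\sigma(Q)$. A ball meeting $Q'$ was never deleted. By continuity, $\sigma$ of its intersection with $Q'$ is at least its weight. ∎

**Lemma 1.4** (see [Se, §1.2]). *Let $H$ be a pro-$p$ group topologically generated by $a_1,\dots,a_r$, and let $P$ be a closed normal subgroup. Then every element of $\overline{[P,H]}$ has the form $[y_1,a_1]\cdots[y_r,a_r]$ with $y_i\in P$.*

*Proof.* By compactness we may assume that $H$ is finite. Put $P_0=P$ and $P_{j+1}=[P_j,H]$. Let $j\ge1$ and work modulo $P_{j+1}$. Then $P_j$ is central and the commutator map $P_{j-1}\times H\to P_j$ is bimultiplicative. So each element of $P_j$ is a product $\prod_i[z_i,a_i]$ with $z_i\in P_{j-1}$. Also $[y_iz_i,a_i]=[y_i,a_i][z_i,a_i]$. Thus an expression valid modulo $P_j$ can be corrected to one valid modulo $P_{j+1}$. ∎

We quote three further results. The first is Frostman's lemma, in the generality proved by Howroyd [H]. The second is Ruzsa's triangle inequality [TV]. The third is Razmyslov's theorem on central polynomials [R].

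**Lemma 1.5.** *A Borel subset of $K^a$ of positive dimension contains the compact support of a probability measure $\mu$ such that, for some $s>0$, every ball of radius $\delta$ has measure $\lesssim\delta^s$.*

**Lemma 1.6.** *Subsets $U,V,W$ of a finite group satisfy $|W|\,|UV|\le|UW|\,|W^{-1}V|$.*

**Lemma 1.7.** *For each $a$ there is a multilinear noncommutative polynomial with integer coefficients whose values on $M_a(K)$ are scalar and are not all zero.*

We will need two corollaries.

**Corollary 1.8.** *A Borel set of positive dimension is thick. If $\Gamma\subset GL_a(K)$ is a thick subgroup and $U$ is an open subgroup of $GL_a(K)$, then $\Gamma\cap U$ is thick.*

*Proof.* The support of the measure in Lemma 1.5 has dimension at least $s$. For the second claim, let $A\subset\Gamma^{\times r}$ be compact of positive dimension. One of the finitely many sets $A\cap xU^{\times r}$, $x\in A$, has positive dimension. Translate it by $x^{-1}$. ∎

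**Corollary 1.9.** *Let $X,S,Z$ be subsets of a finite group, with $S=S^{-1}$ and $|X|,|Z|\ge\theta>0$. Then*
$$|S^l|\le\theta\left(\frac{|XSZ|}{\theta}\right)^l.$$

*Proof.* Let $W_i=Z$ for odd $i$ and $W_i=X^{-1}$ for even $i$. Then $W_i^{-1}SW_{i+1}$ is $XSZ$ or its inverse. Lemma 1.6 gives
$$|XS^{i+1}W_{i+1}|\le|XS^iW_i|\,\frac{|XSZ|}{\theta},$$
and we iterate. ∎

We also use Steinhaus's theorem: a subgroup containing a compact set of positive Haar measure is open.

## §2 Subrings

The following proposition contains Theorem A.

**Proposition 2.1.** *Let $E$ be a thick subring of $K$. Then the conclusion of Theorem A holds. Moreover, every additive subgroup $V\subset K^a$ with $EV\subset V$ is closed.*

*Proof.* Take $\mu$ as in Lemma 1.5, with compact support $A\subset E^{\times r}$. Passing to a Cartesian power, we may assume that $s>1$. If $z\ne0$ and $u$ is uniform in $\mathcal O^r$, then $u\cdot z$ is uniform in the ball of radius $|z|$ about $0$. Hence
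$$\int_{\mathcal O^r}q^n\,(\mu\times\mu)\{(x,y):|u\cdot(x-y)|\le q^{-n}\}\,du\le\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|}<\infty.$$
By Fatou's lemma, there is a $u$ for which the integrand is bounded along infinitely many $n$. For these $n$, Cauchy–Schwarz shows that $u\cdot A$ meets $\gtrsim q^n$ balls of radius $q^{-n}$. So the compact set $u\cdot A$ has positive measure.

Let $E_0\subset E$ be the $\sigma$-compact ring generated by the coordinates of the points of $A$. We have shown that
$$U=u_1E_0+\dots+u_rE_0$$
is open. The set of ratios
$$L_0=\{x/y:x,y\in E_0,\ y\ne0\}$$
is a $\sigma$-compact field. Since $E_0$ contains an infinite compact set, it has arbitrarily small nonzero elements. Therefore $K=u_1L_0+\dots+u_rL_0$.

Let $\Pi:K\to K$ be an $L_0$-linear projection onto $L_0$. Its graph is a finite-dimensional $L_0$-space, and so is $\sigma$-compact. By Lemma 1.1, $\Pi$ is continuous, and its fixed set $L_0$ is closed. If $b\in E_0$ is a common denominator of the $\Pi(u_i)$, then
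$$b(U\cap L_0)\subset b\,\Pi(U)\subset E_0.$$
Thus $E_0$ is open in the local field $L_0$.

Now choose $v_1,\dots,v_j\in V$ forming a basis of the $L_0$-span of $V$. Then $V$ contains $\sum E_0v_i$. So $V$ is open in that span, and hence closed.

Finally take $V=E$. Its span $L$ is a finite-dimensional domain over $L_0$, so it is a closed subfield. If $K/L$ has ramification index $e$ and residue degree $f$, then $\dim_HL=1/(ef)=1/[K:L]$. ∎

**Corollary 2.2.** *Let $\Gamma\subset GL_a(K)$ be a thick subgroup which spans $M_a(K)$ over $K$. Then every $\Gamma$-invariant additive subgroup of $K^a$ is closed.*

*Proof.* Let $E$ be the ring of scalar matrices in the additive group generated by $\Gamma$. By Proposition 2.1, it suffices to show that $E$ is thick.

The polynomial of Lemma 1.7 is nonzero at some tuple from $\Gamma$. Fixing all variables but the first, we get a nonzero linear functional $f$ on $M_a(K)$ with $f(\Gamma)\subset E$. The common kernel of the functionals $x\mapsto f(\gamma x\gamma')$, for $\gamma,\gamma'\in\Gamma$, is a proper two-sided ideal, and so is zero. Finitely many of them give a linear embedding $M_a(K)\to K^b$ which sends $\Gamma$ into $E^{\times b}$. ∎

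## §3 Characters of congruence subgroups

In §§3–5, $\mathbf G\subset SL_D$ is as in the Main Theorem and $\mathfrak g\subset M_D(K)$ is its Lie algebra. For $n\ge1$ put
$$G_n=\{g\in\mathbf G(K):|g-1|\le q^{-n}\},\qquad\mathfrak g_n=\{X\in\mathfrak g:|X|\le q^{-n}\}.$$
We fix a sufficiently large $n_0$ and write $G=G_{n_0}$. This is a Zariski dense pro-$p$ group, on which $|g-h|$ is a bi-invariant metric. We write $\lambda$ for Haar probability measure on $G$ and on its powers.

Let $\ell(g)$ be the image of $g-1$ under a fixed linear projection onto $\mathfrak g$. By the implicit function theorem, for $n_0$ large, $\ell$ is an isometry from $G$ onto $\mathfrak g_{n_0}$, and
$$|\ell(g)-(g-1)|\lesssim|g-1|^2.\tag{3.1}$$
In particular, $\ell$ carries $\lambda$ to Haar measure.

Fix a polynomial $\zeta$ over $\overline K$ with $\zeta(1)=1$ which vanishes at all other central points of $\mathbf G$. We take $n_0$ so large that $|\zeta|=1$ on $G$.

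**Lemma 3.1.** *(a) If $\rho$ is a nontrivial representation of $\mathbf G$ over a finite extension of $K$, then $|x-1|^C\lesssim|\rho(x)-1|$ for $x\in G$.*

*(b) For $x\in G$ and $\xi\in\mathfrak g^*$ of norm $1$, the coadjoint action satisfies*
$$|x-1|^C\lesssim\max_{g\in G}|xg\xi-g\xi|.$$

*Proof.* Every geometric point of $\ker\rho$ is central. So (a) follows from Lemma 1.2, applied to the entries of $\zeta(x)(x-1)$.

For (b), we first note that $\mathbf G$ fixes no nonzero vector of $\mathfrak g^*\otimes\overline K$. Indeed, an invariant functional vanishes on the root spaces and on all brackets, and hence on the derivatives of the coroots. These derivatives span the Lie algebra of a maximal torus, because $\mathbf G$ is simply connected.

Use an $\mathcal O$-basis of the unit ball of $\mathfrak g^*$. Multiplying $\xi$ by a unit, we may assume that some coordinate $\xi_i$ equals $1$. On the variety $\mathbf G\times\{\xi_i=1\}$, consider the equations $xg\xi=g\xi$ for $g\in G$. Finitely many of them imply the rest. At any solution, $x$ acts trivially on the subrepresentation generated by $\xi$. This subrepresentation is nontrivial, so $x$ is central. We apply Lemma 1.2 as before. ∎

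**Lemma 3.2.** *Let $\mathcal F\subset K[\mathbf G]$ be a finite-dimensional space. For every nonzero $f\in\mathcal F$,*
$$\lambda\{g\in G:|f(g)|\le\delta\max_G|f|\}\lesssim\delta^c.$$

*Proof.* The coordinates $y$ of $\ell$ form a transcendence basis of $K(\mathbf G)$. Write $f=\sum u_if_i$ in a basis of $\mathcal F$. Clearing denominators in the characteristic polynomial of $f$ over $K(y)$, we get
$$b_0f^e+b_1f^{e-1}+\dots+b_e=0.$$
Here the $b_j\in K[u,y]$ are fixed polynomials, and $b_e(u,\cdot)\ne0$ whenever $u\ne0$.

Normalize so that $\max_G|f|=1$. Then $u$ ranges over a compact set not containing $0$. So $b_e(u,\cdot)$ has a coefficient of size $\gtrsim1$, and
$$|b_e(u,\ell(g))|\lesssim|f(g)|.$$
It remains to use the standard estimate for polynomials: a polynomial of bounded degree with a coefficient of size $\gtrsim1$ is $\lesssim\delta$ only on a subset of the unit ball of measure $\lesssim\delta^c$. This follows by factoring in one variable, and by Fubini's theorem in general (see [KT]). ∎

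Let $\pi$ be an irreducible continuous unitary representation of $G$, with character $\chi_\pi$ and degree $d_\pi$. Its *level* is the least $n\ge n_0$ with $G_n\subset\ker\pi$. We have
$$\sum_{\pi\text{ of level }n}d_\pi^2\le[G:G_n]\le q^{D^2n}.\tag{3.2}$$
The next proof uses coadjoint orbits in the spirit of Howe [Ho].

**Proposition 3.3.** *If $\pi$ has level $n$ and $1\ne x\in G$, then*
$$\frac{|\chi_\pi(x)|}{d_\pi}\lesssim|x-1|^{-C}q^{-cn}.$$

*Proof.* We may assume that $n$ is large. Let $m=\lceil2n/3\rceil$. By (3.1), $\ell$ induces a $G$-equivariant isomorphism $G_m/G_n\to\mathfrak g_m/\mathfrak g_n$.

Fix a character $\psi$ of $K$ which is trivial on $\mathcal O$ but not on $t^{-1}\mathcal O$. The characters of $\mathfrak g_m/\mathfrak g_n$ are the maps $\psi\circ\xi$ with $\xi\in\mathfrak g^*$ and $|\xi|\le q^n$. Here $\xi$ is determined modulo functionals of norm at most $q^m$.

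By Clifford's theorem, the characters occurring in $\pi|_{G_m}$ form a single $G$-orbit and have equal multiplicities. They have $|\xi|=q^n$, since $\pi$ is nontrivial on $G_{n-1}$. The operator $\pi(x)$ permutes the isotypic spaces, and only those which it preserves contribute to its trace. Therefore
$$\frac{|\chi_\pi(x)|}{d_\pi}\le\lambda\{g:|xg\xi_0-g\xi_0|\le q^{m-n}\},\qquad\xi_0=t^n\xi.$$
The coordinates of $g\mapsto xg\xi_0-g\xi_0$ are matrix coefficients of the coadjoint representation. By Lemma 3.1(b), one of them has maximum $\gtrsim|x-1|^C$. Apply Lemma 3.2 to it. ∎

**Corollary 3.4.** *There is an integer $k_0$ with the following property. If $1\ne x\in G$ and $g_1,\dots,g_{k_0}$ are independent and uniform in $G$, then $\prod_ig_ixg_i^{-1}$ has a density which is $\lesssim|x-1|^{-C}$.*

*Proof.* By Schur's lemma, the Fourier coefficient of this distribution at $\pi$ is the scalar $(\chi_\pi(x)/d_\pi)^{k_0}$. Its Fourier series is dominated by $\sum_\pi d_\pi^2|\chi_\pi(x)/d_\pi|^{k_0}$. Take $ck_0>D^2$, and use (3.2) and Proposition 3.3. ∎

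We also recover two known facts.

**Corollary 3.5.** *The closures of the terms $\gamma_j(G)$ of the lower central series are open. Every dense subgroup of $G$ contains a finite set which topologically generates $G$.*

*Proof.* Suppose that a closed normal subgroup contains some $x\ne1$. The irreducible representations of the quotient have $\chi_\pi(x)=d_\pi$, so their levels are bounded. Hence the subgroup is open. This applies to $\overline{\gamma_j(G)}$, because $G$ is Zariski dense and so is not nilpotent. In particular the Frattini subgroup of $G$ is open, which gives the second claim. ∎

## §4 Conjugation by words

In this section and the next, $\Gamma$ is a dense, thick, $\sigma$-compact subgroup of $G$.

**Proposition 4.1.** *For each $N\ge2$ there is an open subgroup $G'\subset G$ with the following property. For every $g\in G'$ there are $a_1,\dots,a_b\in\Gamma$ and signs $e_1,\dots,e_b$ such that*
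$$gxg^{-1}\equiv\prod_{i=1}^ba_ix^{e_i}a_i^{-1}\pmod{G_{Nm}}\qquad\text{for all }m\ge n_0\text{ and all }x\in G_m.\tag{4.1}$$

*Proof.* Choose a finite extension $K'$ of $K$, with ring of integers $\mathcal O'$, over which the conjugation action of $\mathbf G$ on $M_D$ has absolutely irreducible composition factors. Let $X=(X_{uv})$ be a matrix of indeterminates, and put
$$R=\mathcal O'[X_{uv}]/(X_{uv})^N,\qquad I=(X_{uv})\subset R,\qquad J=1+M_D(I),\qquad\iota=1+X.$$
Then $GJ$ is a pro-$p$ subgroup of $GL_D(R)$, and $G\cap J=1$.

The groups $1+M_D(I^j)$ form a central series of $J$. Its factors are direct sums of copies of $M_D(\mathcal O')$, on which $G$ acts by conjugation. Refine it to a central series
$$J=J_0\supset J_1\supset\dots\supset J_h=1$$
of closed subgroups normalized by $G$, such that $J_i/J_{i+1}$ is a lattice in an absolutely irreducible representation $\rho_i$ of $\mathbf G$ over $K'$.

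If $\rho_i$ is nontrivial, then $\rho_i(\Gamma)$ is thick by Lemma 3.1(a). It spans the full matrix algebra by Burnside's theorem, since $\Gamma$ is Zariski dense. So Corollary 2.2, applied over $K'$, gives
$$\text{if $\rho_i$ is nontrivial, every $\Gamma$-invariant subgroup of $J_i/J_{i+1}$ is closed.}\tag{4.2}$$

Let $\Delta$ be the $\sigma$-compact group generated by $\Gamma$ and $\iota$, and let $H$ be its closure. Then $H$ contains $G$. By Corollary 3.5, $H$ is topologically generated by finitely many elements of $\Delta$. The group $\Delta_0=\Delta\cap J$ is generated by the $\Gamma$-conjugates of $\iota$. Put
$$\Delta_{i+1}=[\Delta_i,\Delta],\qquad P_i=\overline{\Delta_i}.$$
The $P_i$ are normal in $H$, and $P_{i+1}=\overline{[P_i,H]}$. We claim that
$$P_i\subset\Delta J_i\qquad(0\le i\le h).\tag{4.3}$$

This is clear for $i=0$. Assume it for some $i<h$. Replace all groups by their images modulo $J_{i+1}$, and write $Z$ for the image of $J_i$. Then $Z$ is central in $J$ and $P_i\subset\Delta Z$. We must show that $P_{i+1}\subset\Delta$. There are two cases.

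In the first case, $\rho_i$ is trivial, so $Z$ is central in $GJ$. Then $[y,a]\in\Delta$ for all $y\in P_i$ and $a\in\Delta$. Lemma 1.4 gives $P_{i+1}\subset\Delta$.

In the second case, $\rho_i$ is nontrivial, and $Z_0=\Delta\cap Z$ is closed by (4.2). The group $\Delta'=\Delta\cap P_iZ$ is $\sigma$-compact and satisfies $\Delta'Z=P_iZ$. Therefore
$$yZ\longmapsto yZ_0\qquad(y\in\Delta')$$
defines a homomorphism of compact groups $P_iZ/Z\to P_iZ/Z_0$ with $\sigma$-compact graph. By Lemma 1.1, its image $\Delta'/Z_0$ is compact. Hence $\Delta'$ is closed. It contains $\Delta_i$, so it contains $P_i$ and $P_{i+1}$. This proves (4.3).

In particular $P_h\subset\Delta$. The three subgroups lemma gives $[P_0,\gamma_h(H)]\subset P_h$. Let $G'=\overline{\gamma_h(G)}$, which is open by Corollary 3.5. For $g\in G'$ we obtain $g\iota g^{-1}\in\Delta\cap J=\Delta_0$. This is an identity
$$g\iota g^{-1}=\prod_ia_i\iota^{e_i}a_i^{-1}$$
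in $GL_D(R)$, with $a_i\in\Gamma$. For $x\in G_m$, the substitution $X=x-1$ defines a ring homomorphism $R\to\mathcal O'/t^{Nm}\mathcal O'$. It turns this identity into (4.1). ∎

## §5 From one scale to all scales

Fix a measure $\mu$ as in Lemma 1.5, with compact support in $\Gamma^{\times r}$. By a *source* we mean a nonempty compact subset of a Cartesian power of $\Gamma$.

We will interleave samples from $\mu$ with constants from $\Gamma$. As in [S], the constants must avoid an exceptional set, and we try a finite family of candidates. The difficulty is that one family must serve at every scale. We will choose it through nested pieces of a source, so we need estimates which hold on every piece.

**Lemma 5.1.** *For each $\epsilon>0$ there are a source $\Omega_0$, an integer $l$, and a power of two $M\ge2$ such that the following holds for all large $n$. Given any $n$-piece of $\Omega_0$, let $S\subset\Gamma$ consist of $1$, the coordinates of the points of the piece, and their inverses. Then*
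$$\lambda(S^lG_{Mn})\ge q^{-\epsilon Mn}.$$

*Proof.* Apply Lemma 1.3 to $\mu$. We get a source $A$ whose $m$-pieces have measure $\gtrsim q^{-(rD^2+1)m}$. By the bound in Lemma 1.5, they have diameter at least $q^{-C_1m}$ for large $m$. If $|x-1|\ge q^{-C_1m}$ and $m$ is large, the density in Corollary 3.4 is at most $q^{C_2m}$. Neither $C_1$ nor $C_2$ depends on $\epsilon$. Choose a power of two $N\ge2$ with $\epsilon N\ge C_2+1$.

Given signs $e_1,\dots,e_b$ and a compact set $B\subset\Gamma^{\times b}$, let $U(B)$ be the set of $g\in G$ which satisfy (4.1) for some $(a_1,\dots,a_b)\in B$. Condition (4.1) is closed. So $U(B)$ is compact, and $U$ commutes with finite unions and decreasing intersections.

By Proposition 4.1 and $\sigma$-compactness, countably many sets of this kind cover $G'$. Fix the signs and a compact set $Q$ with $\lambda(U(Q))>0$. Apply Lemma 1.3 to $\sigma(B)=\lambda(U(B))$. We get a source $Q'$ whose $n$-pieces $B$ satisfy $\lambda(U(B))\ge q^{-C_3n}$ for large $n$. Choose a power of two $M'\ge\max(1,k_0C_3)$, and put
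$$\Omega_0=A\times Q',\qquad l=4bk_0,\qquad M=NM',\qquad m=M'n.$$

Let $A'\times B$ be an $n$-piece of $\Omega_0$. Since $A'$ contains an $m$-piece of $A$, there is an $x\in S^2$ with
$$q^{-C_1m}\le|x-1|\le q^{-m}.$$
By (4.1), we have $gxg^{-1}\in S^{4b}G_{Mn}$ for all $g\in U(B)$. So the random product in Corollary 3.4 lies in $S^lG_{Mn}$ with probability at least $q^{-k_0C_3n}\ge q^{-m}$. The bound on its density gives
$$\lambda(S^lG_{Mn})\ge q^{-(C_2+1)m}\ge q^{-\epsilon Mn}.\qquad∎$$

The products in $S^l$ use many different points of the same piece. We now obtain a large set from a single coordinate of a single variable point.

**Lemma 5.2.** *For each $\epsilon>0$ there are a source $\Omega$ and a power of two $M\ge2$ such that, for all large $n$, every $n$-piece of $\Omega$ has a coordinate projection $Y\subset\Gamma$ with*
$$\lambda(YG_{Mn})\ge q^{-2\epsilon Mn}.$$

*Proof.* Take $\Omega_0,l,M$ from Lemma 5.1. Call a source *$\tau$-good* if it has the required property with $\tau$ in place of $2\epsilon$. Every source is $D^2$-good by (3.2). So it suffices to construct a $(\tau-\frac\epsilon{2l})$-good source from a $\tau$-good source $\Omega$ with $\tau\ge2\epsilon$.

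Let $\Omega'$ be the image of $\Omega\times\Omega_0\times\Omega$ under the map
$$(u,a,v)\longmapsto(u_i\,a_j^{e}\,v_{i'})_{i,j,i',e},$$
where $i,j,i'$ run over all coordinates and $e\in\{-1,0,1\}$. This map is $1$-Lipschitz. So every $n$-piece of $\Omega'$ contains the image of a product $B_1\times B_0\times B_2$ of three $n$-pieces.

Let $\theta=q^{-\tau Mn}$. Choose coordinate projections $X$ of $B_1$ and $Z$ of $B_2$ whose images in $G/G_{Mn}$ have density at least $\theta$. Let $S$ be the set attached to $B_0$ in Lemma 5.1. Corollary 1.9 is homogeneous, so it applies to densities in $G/G_{Mn}$. It gives
$$\lambda(XSZG_{Mn})\ge\theta\left(\frac{q^{-\epsilon Mn}}\theta\right)^{1/l}\ge\theta\,q^{\epsilon Mn/l}.$$
The set $XSZ$ is covered by the coordinate projections of our piece of $\Omega'$, and their number does not depend on $n$. For large $n$, one of them has density at least $\theta q^{\epsilon Mn/(2l)}$ in $G/G_{Mn}$. ∎

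Next we bound the exceptional set. We use interleaved products, whose mixing in finite groups was studied by Gowers and Viola [GV]. Let $k$ be a multiple of $r$. For $g\in G^{\times k}$, let $\nu_g$ be the distribution of
$$x_1g_1x_2g_2\cdots x_kg_k,$$
where $(x_1,\dots,x_k)$ has distribution $\mu^{\times(k/r)}$. Define
$$\mathcal E_n(g)=\sum_{\pi\text{ of level }n}d_\pi\|\pi(\nu_g)\|_{HS}^2,\qquad\Xi_n=\{g\in G^{\times k}:\mathcal E_n(g)>q^{-n}\}.$$
The set $\Xi_n$ is a union of cosets of $G_n^{\times k}$.

**Lemma 5.3.** *There are $\eta>0$ and $k$, with $\eta k\ge1$, such that $\lambda(\Xi_n)\le q^{-2\eta kn}$ for all large $n$.*

*Proof.* The quantity $\|\pi(\nu_g)\|^2_{HS}$ is the average, over independent $x$ and $y$, of
$$\chi_\pi\big(g_k^{-1}x_k^{-1}\cdots g_1^{-1}x_1^{-1}y_1g_1\cdots y_kg_k\big).$$
Integrate in $g_1,\dots,g_k$ in turn, using Schur's lemma each time. We get
$$\int\|\pi(\nu_g)\|_{HS}^2\,d\lambda(g)=d_\pi\beta_\pi^{k/r},\qquad\beta_\pi=\iint\prod_{i=1}^r\frac{\chi_\pi(x_i^{-1}y_i)}{d_\pi}\,d\mu(x)\,d\mu(y).$$
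Let $\pi$ have level $n$. Treating the pairs with $|x-y|\le\delta$ separately, we find from Lemma 1.5 and Proposition 3.3 that
$$|\beta_\pi|\lesssim\delta^s+\delta^{-C}q^{-cn}.$$
Take $\delta$ to be a small power of $q^{-n}$. Then $|\beta_\pi|\le q^{-3r\eta n}$ for large $n$, with $\eta>0$ independent of $k$. Choose $k$ with $\eta k\ge D^2+1$. By (3.2),
$$\int\mathcal E_n\,d\lambda\le q^{D^2n-3\eta kn}\le q^{-n}q^{-2\eta kn}.$$
Markov's inequality finishes the proof. ∎

*Proof of the Main Theorem.* Suppose that the given subgroup is thick and has open closure. Take $n_0$ so large that this closure contains $G$. The intersection of the subgroup with $G$ is dense in $G$, and it is thick by Corollary 1.8. Inside it, take the group generated by a countable dense set and by the coordinates of a compact set witnessing thickness. It suffices to show that this group is open. So we may assume that $\Gamma$ is as in §4.

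Take $\eta$ and $k$ from Lemma 5.3. Then take $\Omega$ and $M=2^T$ from Lemma 5.2 with $\epsilon=\eta/4$. A point of $\Omega^{\times k}$ is a finite list of elements of $\Gamma$. We say that it *handles* the level $j$ if some $k$-tuple of elements from this list lies outside $\Xi_j$.

We claim that, for all $n$ at least some $n_1$, every $n$-piece of $\Omega^{\times k}$ contains an $Mn$-piece whose points all handle every level in $[Mn/2,Mn]$.

Indeed, the given piece is a product of $k$ pieces of $\Omega$. Let $Y_1,\dots,Y_k$ be the coordinate projections supplied by Lemma 5.2. For large $n$,
$$\lambda\Big(\prod_{i=1}^kY_iG_{Mn}\Big)\ge q^{-\eta kMn/2}>2q^{-\eta kMn}\ge\lambda\Big(\bigcup_{Mn/2\le j\le Mn}\Xi_j\Big),$$
where the product on the left is Cartesian. The set on the right is a union of cosets of $G_{Mn}^{\times k}$. So some point of $Y_1\times\dots\times Y_k$ avoids it, together with its whole coset. Lift this point to the given piece, and take the $Mn$-piece containing the lift. This proves the claim.

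Start with any $n\ge n_1$ and apply the claim repeatedly. By compactness, the nested pieces have a common point in $\Omega^{\times k}$. This point handles all levels in
$$\bigcup_{i\ge1}\,[M^in/2,\ M^in].$$
Do this for $n=n_1,2n_1,\dots,2^{T-1}n_1$. The resulting intervals cover $[Mn_1/2,\infty)$. Let $F\subset\Gamma$ be the finite set of all entries of the $T$ points obtained. Then for every large $j$, some $g\in F^{\times k}$ has $\mathcal E_j(g)\le q^{-j}$.

Let $\nu$ be the convolution, in any order, of the measures $\nu_g$ with $g\in F^{\times k}$. Its support is a compact subset of $\Gamma$. Each $\pi(\nu_g)$ has operator norm at most $1$, so $\|\pi(\nu)\|_{HS}\le\|\pi(\nu_g)\|_{HS}$ for every such $g$. Hence, for all large $j$,
$$\sum_{\pi\text{ of level }j}d_\pi\|\pi(\nu)\|_{HS}^2\le q^{-j}.$$
By Plancherel's theorem, $\nu$ has a density in $L^2(G)$. So $\Gamma$ contains a compact set of positive measure, and is open. ∎

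## §6 Zariski dense subgroups

If $\mathbf H$ is an adjoint group, its commutator map lifts canonically to a morphism $\kappa:\mathbf H\times\mathbf H\to\widetilde{\mathbf H}$. We use the following form of Pink's theorem [P, Theorem 0.2 and §1].

**Theorem 6.1.** *Let $\mathbf G$ be absolutely simple and adjoint over $K$, and let $P\subset\mathbf G(K)$ be a compact Zariski dense subgroup. Then there are a closed subfield $L$ with $[K:L]<\infty$, an absolutely simple adjoint group $\mathbf H$ over $L$, and an isogeny $\varphi:\mathbf H_K\to\mathbf G$ with nonzero derivative, with the following properties. We have $P\subset\varphi(\mathbf H(L))$, and the elements $\kappa(x,y)$ with $x,y\in\varphi^{-1}(P)$ generate a subgroup of $\widetilde{\mathbf H}(L)$ with open closure. Outside characteristics $2$ and $3$, $\varphi$ is an isomorphism.*

*Proof of Theorem B.* Embed $\mathbf G$ in some $SL_D$, and let $\Gamma_n=\{\gamma\in\Gamma:|\gamma-1|\le q^{-n}\}$. These groups are thick by Corollary 1.8, and in particular infinite. Their Zariski closures stabilize at an infinite algebraic subgroup. This subgroup is normalized by $\Gamma$, because conjugation is continuous. So it is normal, and equals $\mathbf G$.

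Apply Theorem 6.1 to the compact group $P=\overline{\Gamma_1}$. This gives (i).

Since $\mathbf H$ is adjoint, the finite morphism $\varphi$ is injective on geometric points. So it is a homeomorphism from $\mathbf H(L)$ onto a closed subgroup, and it is Lipschitz on compact sets. It follows that $\Sigma=\varphi^{-1}(\Gamma_1)\subset\mathbf H(L)$ is thick, Zariski dense, and dense in the compact group $\varphi^{-1}(P)$.

Let $\Sigma'\subset\widetilde{\mathbf H}(L)$ be the group generated by $\kappa(\Sigma\times\Sigma)$. Its image in $\mathbf G(K)$ lies in $\Gamma$, and its closure is open by Theorem 6.1. We check that it is thick.

By Zariski density, there are $y_1,\dots,y_j\in\Sigma$ whose common centralizer in $\mathbf H(\overline K)$ is trivial. Then $x\mapsto(\kappa(x,y_i))_i$ is injective on geometric points. By Lemma 1.2,
$$|x-x'|^C\lesssim\max_i|\kappa(x,y_i)-\kappa(x',y_i)|\qquad(x,x'\in\Sigma).$$
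This map sends $\Sigma$ into $(\Sigma')^{\times j}$, so $\Sigma'$ is thick. The Main Theorem was proved for thick subgroups, and applying it over $L$ shows that $\Sigma'$ is open. This gives (ii).

Under the additional hypotheses, $\varphi$ is an isomorphism and $\widetilde{\mathbf H}\to\mathbf H$ is étale. So $\Sigma$ is open in $\mathbf H(L)$. Being relatively compact, it is compact. Hence $\Gamma_1$ is compact and $\Gamma$ is closed. Finally, $\Gamma$ is a countable union of cosets of $\Gamma_1$, and $\Gamma_1$ is locally bi-Lipschitz to an open subset of $L^{\dim\mathbf G}$, with the metric induced from $K$. Therefore $\dim_H\Gamma=\dim\mathbf G/[K:L]$. ∎

## References

[B] J. Bourgain, *On the Erdős–Volkmann and Katz–Tao ring conjectures*, Geom. Funct. Anal. 13 (2003).

[BS] Y. Barnea and A. Shalev, *Hausdorff dimension, pro-$p$ groups, and Kac–Moody algebras*, Trans. Amer. Math. Soc. 349 (1997).

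[EM] G. A. Edgar and C. Miller, *Borel subrings of the reals*, Proc. Amer. Math. Soc. 131 (2003).

[EV] P. Erdős and B. Volkmann, *Additive Gruppen mit vorgegebener Hausdorffscher Dimension*, J. Reine Angew. Math. 221 (1966).

[GV] W. T. Gowers and E. Viola, *Interleaved group products*, SIAM J. Comput. 48 (2019).

[H] J. D. Howroyd, *On dimension and on the existence of sets of finite positive Hausdorff measure*, Proc. London Math. Soc. 70 (1995).

[Ho] R. Howe, *Kirillov theory for compact $p$-adic groups*, Pacific J. Math. 73 (1977).

[KS] N. H. Katz and C.-Y. Shen, *Garaev's inequality in finite fields not of prime order*, Online J. Anal. Comb. 3 (2008).

[KT] D. Kleinbock and G. Tomanov, *Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).

[LS] E. Lindenstrauss and N. de Saxcé, *Hausdorff dimension and subgroups of $SU(2)$*, Israel J. Math. 209 (2015).

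[P] R. Pink, *Compact subgroups of linear algebraic groups*, J. Algebra 206 (1998).

[R] Yu. P. Razmyslov, *On a problem of Kaplansky*, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

[S] N. de Saxcé, *Borelian subgroups of simple Lie groups*, Duke Math. J. 166 (2017); arXiv:1408.1579.

[Se] D. Segal, *Words: notes on verbal width in groups*, Cambridge University Press, 2009.

[SG] A. Salehi Golsefidy, *Sum-product phenomena: $\mathfrak p$-adic case*, J. Anal. Math. 142 (2020).

[TV] T. Tao and V. Vu, *Additive combinatorics*, Cambridge University Press, 2006.
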